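\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hau}{\mathcal{H}}
\newcommand{\de}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\Fr}{\mathcal{N}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\step}[1]{\par\medskip\noindent\fbox{\textit{#1}}\ }
\DeclareMathOperator{\dist}{dist}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
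\numberwithin{equation}{section}

\begin{document}
\title{Rigidity with higher multiplicity for the abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire critical points of the self-dual $U(1)$-Yang--Mills--Higgs functional on $\R^n=\R^2_y\times\R^{n-2}_z$ beyond multiplicity one. In every dimension, we show that a critical point whose curvature grows at most polynomially is two-dimensional if its vorticity set lies in $\{|y|\le C+\gamma\log(1+|z|)\}$ with $\gamma<1$. This proves the Gibbons conjecture for this model with arbitrary multiplicity. If the energy density at infinity matches the degree $N$, any subpolynomial growth is allowed, and for $n=4$ we reach the sharp exponent $1/|N|$. We also show that the optimal density threshold in the rigidity theorem of De Philippis, Halavati and Pigati is $4\pi$ for $n\le4$, and at most $\pi^2$ for $n\ge5$. The main tool is an Almgren-type frequency function.
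\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background on the abelian Higgs model}
For a map $u$ with values in $\C$ and a connection $\nabla=d-i\alpha$, the self-dual $U(1)$-Yang--Mills--Higgs energy is
$$E_\epsilon(u,\nabla)=\int e_\epsilon(u,\nabla),\qquad e_\epsilon(u,\nabla)=|\nabla u|^2+\epsilon^2|F_\nabla|^2+\frac{(1-|u|^2)^2}{4\epsilon^2}.$$
Pigati and Stern \cite{PS} proved that, as $\epsilon\to0$, critical points concentrate along stationary integral varifolds of co-dimension two. In the plane, Taubes \cite{Taubes} showed that critical points of finite energy solve the first-order vortex equations, up to conjugation. They have energy $2\pi|N|$, where $N$ is the degree, and are determined up to gauge and conjugation by their $|N|$ zeros, which can be prescribed freely.

At scale $\epsilon$ the picture is described by \emph{entire critical points}, that is, smooth critical points of $E_1$ on $\R^n$. We take $n\ge3$ and write $x=(y,z)\in\R^2\times\R^{n-2}$. The \emph{vorticity set} and the \emph{density at infinity} are
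$$Z:=\{|u|^2\le3/4\},\qquad\Theta:=\limsup_{R\to\infty}\frac1{|B^{n-2}_R|}\int_{B_R^n}e_1(u,\nabla).$$
We call $(u,\nabla)$ \emph{two-dimensional} if it is gauge equivalent to the pullback of one of Taubes's solutions by $(y,z)\mapsto y$. The vacuum is included.

\subsection{The Gibbons conjecture}
For the Allen--Cahn equation, the Gibbons conjecture states that a bounded entire solution tending to $\pm1$ uniformly as $x_n\to\pm\infty$ is one-dimensional. It was proved in \cite{BBG,BHM,Farina}, with no assumption on the energy.

De Philippis, Halavati and Pigati proposed a variant for the abelian Higgs model \cite[Conjecture 1.8]{DHP}: if $\Theta=2\pi$ and $|u|\to1$ as $|y|\to\infty$, uniformly in $z$, then $(u,\nabla)$ is two-dimensional. This is now known, in a stronger form which parallels Savin's theorem \cite{Savin}.

\begin{thm}[\cite{DHP,NW}]\label{t:known}
There is $\tau(n)>0$ such that an entire critical point with $0<\Theta\le2\pi+\tau(n)$ is, up to a rotation, two-dimensional of degree $\pm1$.
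\end{thm}

It was proved for $n\le4$, and for local minimizers, in \cite[Theorem 1.9]{DHP}, by an improvement of flatness. Nguyen and Wang \cite{NW} obtained the general case by adding a monotonicity formula for the excess.

These arguments need multiplicity one. The question of whether rigidity persists for higher multiplicity is raised in \cite{DHP}, right after the conjecture. For the Ginzburg--Landau energy without magnetic field it does not \cite{DPMR}. Under a stability assumption, Badran \cite{Badran} classified the solutions with $\Theta<\infty$ in $\R^3$ and $\R^4$. Minimizers concentrating with higher multiplicity in a closed manifold are studied by Li and Orriols \cite{LO}.

\subsection{Main results}
Our first result answers this question, for arbitrary critical points.

\begin{thm}[Gibbons conjecture with arbitrary multiplicity]\label{t:log}
Let $(u,\nabla)$ be an entire critical point on $\R^n$ such that $\int_{B_R}|F_\nabla|^2$ grows at most polynomially in $R$. Assume that
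$$Z\subseteq\{|y|\le C+\gamma\log(1+|z|)\}$$
for some $C>0$ and $\gamma\in[0,1)$. Then $(u,\nabla)$ is two-dimensional. In particular, this holds if $|u|\to1$ as $|y|\to\infty$, uniformly in $z$.
\end{thm}

Nothing is assumed about the degree, and $\Theta$ is not assumed to be finite. The growth condition on $F_\nabla$ cannot be dropped (Proposition \ref{p:wild}). The logarithmic order is the right one, in view of the solutions in $\R^4$ modelled on a catenoid by Badran and del Pino \cite{BdP}.

The two ends of a catenoid carry opposite degrees. If no such cancellation occurs, much faster growth is allowed. Consider the condition
\begin{equation}\label{e:growth}
Z\subseteq\{|y|\le C(1+|z|)^\beta\}\quad\text{for some }C>0.
\end{equation}
Under \eqref{e:growth}, the degree $N$ of $u(\cdot,z)$ on large circles is well defined and independent of $z$.

\begin{thm}\label{t:power}
An entire critical point on $\R^n$ with $\Theta=2\pi|N|$ is two-dimensional in each of the following cases:
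\begin{itemize}
\item[(i)] \eqref{e:growth} holds for every $\beta>0$;
\item[(ii)] $n\le4$, $N\neq0$, and \eqref{e:growth} holds for some $\beta<1/|N|$.
\end{itemize}
\end{thm}

For $n\ge4$ and $|N|\ge2$ the conclusion fails with $\beta=1/|N|$ (Proposition \ref{p:poly}). So the exponent in (ii) is sharp for $n=4$, and for $n\ge4$ no positive exponent works for all degrees.

Finally, we turn to the constant in Theorem \ref{t:known}. The first value at which that statement visibly fails is $\Theta=4\pi$, the energy of two vortices. We determine the dimensions in which this is the true threshold.

\begin{thm}\label{t:threshold}
If $n\le4$, an entire critical point with $0<\Theta<4\pi$ is, up to a rotation, two-dimensional of degree $\pm1$. If $n\ge5$, there is an entire critical point with $0<\Theta\le\pi^2$ which is not two-dimensional after any rotation.
\end{thm}

\begin{rmk}
We do not know whether (ii) holds for $n\ge5$ and $|N|\ge2$; the case $|N|=1$ is Theorem \ref{t:known}. We also do not determine the best $\gamma$ in Theorem \ref{t:log}, or the exact threshold for $n\ge5$.
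\end{rmk}

The proofs of Theorems \ref{t:log} and \ref{t:power} do not use an improvement of flatness. We divide the monotone quantity of Nguyen and Wang by the second moment $\int|y|^2e_1$, and show that the ratio is almost monotone. It plays the role of Almgren's frequency \cite{Almgren}, with a Gaussian weight as in \cite{Poon}. The usual identities hold here only as inequalities, as in \cite{GS}, and Modica-type bounds give them the right sign. It follows that the vorticity set of a solution which is not two-dimensional spreads at a polynomial rate. When $n=4$ we identify the blow-down with a homogeneous $N$-valued map, and conclude by Wirtinger's inequality, as in the planar theory of Dirichlet minimizers \cite{DS}.

The second moment already appears in the Caccioppoli inequality of \cite{DHP}. Its convexity on the moduli space of vortices, and multivalued limits of minimizers, appear in \cite{LO}.

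\section{The $U(1)$-Yang--Mills--Higgs equations}
We set $m:=n-2$, $\omega:=d\alpha$, $w:=\frac12(1-|u|^2)$ and
$$e:=e_1(u,\nabla)=|\nabla u|^2+|\omega|^2+w^2.$$
The indices $a,b$ range over $\{1,2\}$ and $k,l$ over $\{3,\dots,n\}$. We write $\nabla_zu=(\nabla_ku)$, $\omega_{yz}=(\omega_{ak})$ and $\omega_{zz}=(\omega_{kl})_{k<l}$, and we identify $y$ and $z$ with the vectors $(y,0)$ and $(0,z)$. Constants may depend on the given solution.

The Euler--Lagrange equations are $\nabla^*\nabla u=wu$ and $d^*\omega=\ang{\nabla u,iu}$. We recall some consequences from \cite[Sections 3--4]{DHP}. Entire solutions satisfy $|u|\le1$. With $\psi_{jj'}:=2\ang{i\nabla_ju,\nabla_{j'}u}$, we have
\begin{equation}\label{e:bochner}
(-\Delta+|u|^2)w=|\nabla u|^2,\qquad(-\Delta+|u|^2)\omega=\psi.
\end{equation}
The first identity can be rewritten as
\begin{equation}\label{e:ew}
e=w-\Delta w-(w^2-|\omega|^2).
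\end{equation}
Commuting derivatives and using both equations, we also get
\begin{equation}\label{e:lin}
-\nabla^*\nabla(\nabla_ju)=(|u|^2-w)\nabla_ju-2i\sum_{j'}\omega_{j'j}\nabla_{j'}u.
\end{equation}
The Jacobian $J:=\psi+2w\omega=\omega+d\ang{\nabla u,iu}$ is closed, and $|J|\le e$. The tensor
$$q(v,v'):=\ang{\nabla_vu,\nabla_{v'}u}+\ang{\iota_v\omega,\iota_{v'}\omega}$$
is positive semidefinite, and the stress-energy tensor $T:=e\,\mathrm{Id}-2q$ satisfies $\div T=0$. If $\Theta<\infty$, the normalized energy of balls is monotone in the radius, so $\Theta$ is a limit.

\section{Preliminary estimates}
For $\Theta<\infty$ the following bounds are known. The second one is the improved Modica inequality of \cite{NW} (see also \cite{Badran}), and the others are in \cite{PS,DHP}. We need them under a weaker assumption as well.

\begin{lemma}[Modica-type bounds]\label{l:modica}
Let $(u,\nabla)$ be an entire critical point. Assume either that $\Theta<\infty$, or that $\int_{B_R}|\omega|^2$ grows at most polynomially and \eqref{e:growth} holds with $\beta=\frac12$. Then
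\begin{equation}\label{e:modica}
|\omega|\le w,\qquad|\omega_{12}|+|\omega_{zz}|\le w,\qquad|\nabla u|\le2w,\qquad w\le Ce^{-\dist(\cdot,Z)/4}.
\end{equation}
\end{lemma}

\begin{proof}
Writing $\nabla u=\theta_1+i\theta_2$ with real one-forms, we have $\psi=2\theta_1\wedge\theta_2$. Hence $|\psi|\le|\nabla u|^2$ and $|\psi_{12}|+|\psi_{zz}|\le|\nabla u|^2$. Let $\Omega$ be a constant two-form, either of unit length or of the form $\pm dy_1\wedge dy_2+\Omega'$, where $\Omega'$ is a form on $\R^m$ with $|\Omega'|\le1$. By \eqref{e:bochner}, $v:=(\ang{\omega,\Omega}-w)^+$ satisfies $\Delta v\ge|u|^2v$. The first two bounds follow if $v=0$.

If $\Theta<\infty$, the mean of $v^2$ on $B_R$ tends to zero, so the subharmonic function $v$ vanishes. In the second case, $M(R):=\sup_{B_R}v$ grows at most polynomially. If $B_1(x')\cap Z=\emptyset$, then $\Delta v\ge\frac34v$ on this ball, and so $v(x')\le(1-c)\sup_{B_1(x')}v$. For $R$ large and $x\in B_{2R}$, this applies to at least half of the points $x'\in B_{R^{2/3}}(x)$. The mean value inequality gives
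$$M(s)\le(1-c/2)M(s+R^{2/3}+1)\quad\text{for }s\le2R.$$
Iterating, $M(R)\le Ce^{-c'R^{1/3}}M(2R)\to0$, so again $v=0$.

By \eqref{e:lin} and Kato's inequality, $\Delta|\nabla u|\ge(|u|^2-3w)|\nabla u|$. Thus $W:=|\nabla u|-2w$ satisfies
$$\Delta W\ge|u|^2W+|\nabla u|(2W+w)\ge2W^2\quad\text{on }\{W>0\},$$
and $W\le0$ by the Keller--Osserman bound. Finally, outside $Z$ we have $\Delta w\ge(|u|^2-4w)w\ge w/4$. Comparison with a radial solution on the ball of radius $\dist(x,Z)$ about $x$ gives the last bound.
\end{proof}

\section{The excess and a frequency function}\label{s:freq}
In this section $(u,\nabla)$ is an entire critical point satisfying \eqref{e:modica}, and \eqref{e:growth} holds for some $\beta\in(0,\frac12)$. Up to conjugating the pair, we assume $N\ge0$. Then
\begin{equation}\label{e:tail}
e\le6w^2,\qquad w\le C\exp\big(-c|y|+C(1+|z|)^\beta\big),
\end{equation}
and Stokes's theorem gives $\int J_{12}\,dy=\int\omega_{12}\,dy=2\pi N$ on every slice $\R^2\times\{z\}$.

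\subsection{Excess densities}
Let $D:=\nabla_1u+i\nabla_2u$ and $\xi_\pm:=w\mp\omega_{12}\ge0$. We use three densities:
\begin{align*}
\fe&:=e-J_{12}=|D|^2+\xi_+^2+|\nabla_zu|^2+|\omega_{yz}|^2+|\omega_{zz}|^2,\\
\ft&:=\textstyle\sum_kq_{kk}=|\nabla_zu|^2+|\omega_{yz}|^2+2|\omega_{zz}|^2,\\
\fp&:=\tfrac12(T_{11}+T_{22})=|\nabla_zu|^2+\xi_+\xi_-+|\omega_{zz}|^2=\ft+w^2-|\omega|^2.
\end{align*}
The first is the integrand of the excess of \cite{DHP}. The first two bounds in \eqref{e:modica} give
\begin{equation}\label{e:signs}
\ft\le\fp,\qquad\ft\le\fe.
\end{equation}
If $\fe\equiv0$, then $\nabla_ku=0$ and $\iota_{e_k}\omega=0$ for all $k\ge3$. In the gauge obtained by parallel transport from $\{z=0\}$, the pair does not depend on $z$ and solves the vortex equations. So it is two-dimensional.

\begin{lemma}\label{l:D}
The block $T_{yy}:=(T_{ab})$ satisfies $|T_{yy}|\le C(\fp+|D|)$. Moreover, in the sense of distributions,
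\begin{equation}\label{e:D}
-\Delta|D|+\tfrac12|D|\le\fe.
\end{equation}
\end{lemma}

\begin{proof}
We have $T_{11}=\fp+|\nabla_2u|^2-|\nabla_1u|^2+\sum_k(\omega_{2k}^2-\omega_{1k}^2)$, so $|T_{11}|\le2\fp+C|D|$. The same holds after any rotation of $\R^2$, which gives the first claim. By \eqref{e:lin},
$$-\nabla^*\nabla D=(|u|^2+w-2\xi_+)D-2i\sum_k(\omega_{k1}+i\omega_{k2})\nabla_ku.$$
Since $|u|^2+w\ge\frac12$ and $2\xi_+|D|+2|\omega_{yz}||\nabla_zu|\le\fe$, Kato's inequality gives \eqref{e:D}.
\end{proof}

\subsection{Inner variations}
For $t\ge1$ let
$$G_t(z):=(4\pi t)^{-m/2}e^{-|z|^2/4t},\qquad\av{F}=\av{F}_t:=\int_{\R^n}F(y,z)G_t(z)\,dy\,dz.$$
A dot denotes the derivative $t\frac{d}{dt}$. By \eqref{e:tail}, for every $\delta>0$ and every function with $0\le F\le Cw$,
\begin{equation}\label{e:moments}
\av{(1+|z|^2/t)w}\le Ct^\beta,\qquad\av{(1+|y|^2)(1+|z|^2/t)F}\le C_\delta\big(t^{\beta+\delta}\av{F}+t^{-2}\big).
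\end{equation}
Indeed, $\int w\,dy\le C(1+|z|)^{2\beta}$, and the complement of $\{|z|\le t^{1/2+\delta/8},\ |y|\le t^{\beta/2+\delta/4}\}$ contributes less than any power of $1/t$. We define
\begin{gather*}
A:=\av{\fe}=\av{e}-2\pi N,\qquad K:=\av{\ft},\qquad P:=\av{\fp},\\
B:=\frac{\av{q(z,z)}}{2t},\qquad H:=1+\frac12\av{|y|^2e}.
\end{gather*}

\begin{lemma}\label{l:id}
With $\mathcal R:=\frac12\av{|y|^2(q(z,z)/2t-\ft)}$, we have
\begin{equation}\label{e:id}
\dot A=B-K,\qquad\av{q(y,z)}=-2tP,\qquad\dot H=2tP+\mathcal R.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:tail} we can test $\div T=0$ with the vector fields $G_tz$, $G_ty$ and $|y|^2G_tz$. Since $T(y,z)=-2q(y,z)$, we obtain respectively
\begin{align*}
\av{e(|z|^2/2t-m)}&=\av{q(z,z)/t-2\ft},\\
0&=\av{2\fp+q(y,z)/t},\\
\av{|y|^2e(|z|^2/2t-m)}&=\av{|y|^2(q(z,z)/t-2\ft)}-4\av{q(y,z)}.
\end{align*}
It remains to note that $\dot G_t=\frac12(|z|^2/2t-m)G_t$.
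\end{proof}

The first identity and \eqref{e:signs} show that $tA$ is nondecreasing. This is a Gaussian version of the monotonicity formula in \cite{NW}.

\begin{lemma}\label{l:decay}
For every $\delta>0$ we have $P\le C_\delta t^{2\beta+\delta-1}$. If $A(t)\to0$ as $t\to\infty$, then
\begin{equation}\label{e:decay}
H+tA+tP\le C_\delta t^{\beta+\delta},
\end{equation}
and for some $\sigma>0$
\begin{equation}\label{e:eta}
|\mathcal R|+\av{(1+|y|^2)(\fe+|T_{yy}|)}\le\eta(t):=Ct^{-\sigma}.
\end{equation}
The condition $A(t)\to0$ holds if $\Theta=2\pi N$.
\end{lemma}

\begin{proof}
By \eqref{e:moments}, $H+|\mathcal R|\le C_\delta t^{\beta+\delta}(1+\av{e})$. Since $G_t\le2^{m/2}G_s$ for $s\in[t,2t]$, the last identity in \eqref{e:id} gives
$$tP(t)\le C\int_t^{2t}P(s)\,ds\le CH(2t)+C\sup_{[t,2t]}|\mathcal R|.$$
The first claim follows from $\av e\le Ct^\beta$. If $A\to0$, then $\av e$ is bounded, and we get the bounds on $H$ and $P$ in \eqref{e:decay}. As $\dot A\ge-K\ge-P$, we have $A(t)\le\int_t^\infty P(s)\frac{ds}s$, which completes \eqref{e:decay}.

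Testing \eqref{e:D} with $G_t$ and using $|D|\le Cw$, we get $\av{|D|}\le2A+Ct^{\beta-1}$. So $\av{\fe+|T_{yy}|}\le C_\delta t^{\beta+\delta-1}$ by Lemma \ref{l:D}. Since $q(z,z)\le|z|^2\ft\le|z|^2\fe$, \eqref{e:moments} bounds the left-hand side of \eqref{e:eta} by $C_\delta t^{2\beta+2\delta-1}$. This proves \eqref{e:eta}, as $\beta<\frac12$.

Finally, $\av{e\,e^{-|y|^2/4t}}\to\Theta$ when $\Theta$ is finite. This quantity differs from $\av e$ by at most $\av{|y|^2e}/4t\le C_\delta t^{2\beta+\delta-1}$, so $A\to\Theta-2\pi N$.
\end{proof}

\subsection{Almost monotonicity of the frequency}
We define the \emph{frequency} by
$$\Fr(t):=\frac{2tA(t)}{H(t)}.$$

\begin{proposition}\label{p:freq}
Assume that $A(t)\to0$ and that $(u,\nabla)$ is not two-dimensional. Then $\Fr(t)$ converges to a limit $\lambda\in(0,\beta]$. For $t$ large,
\begin{equation}\label{e:doubling}
H(t)\ge t^{\lambda/2},\qquad H(s)\le CH(t)\quad\text{for }1\le s\le2t.
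\end{equation}
Moreover, along some sequence $t=t_j\to\infty$,
\begin{equation}\label{e:pinch}
t\av{\fe-\ft}+t\av{\fp-\ft}+\av{q(z+\lambda y,z+\lambda y)}=o(H).
\end{equation}
\end{proposition}

\begin{proof}
Since $\fe\not\equiv0$, we have $\Fr>0$. The quantities
$$\nu:=\frac{2tP}H,\quad\sa:=\frac{2t(A-K)}H,\quad\sfb:=\frac{2t(P-K)}H,\quad Q:=\frac{\av{q(z+\nu y,z+\nu y)}}H$$
are nonnegative by \eqref{e:signs}, and $\Fr=\nu+\sa-\sfb$.

\step{The differential inequality.}
By \eqref{e:id}, $\av{q(y,z)}=-\nu H$. By \eqref{e:eta},
$$\av{q(y,y)}=H-1-\tfrac12\av{T(y,y)}\le(1+\eta)H.$$
Expanding $Q$, we find $2tB/H\ge Q+(1-\eta)\nu^2$. Hence $f:=tA$ satisfies
\begin{equation}\label{e:f}
\frac{2\dot f}H=\sa+\frac{2tB}H\ge\sa+Q+(1-\eta)\nu^2.
\end{equation}
Since $|\dot H/H-\nu|\le\eta$, we deduce
$$\dot\Fr\ge\sa+Q+(1-\eta)\nu^2-\Fr\nu-\eta\Fr=(1-\nu)\sa+\nu\sfb+Q-\eta(\nu^2+\Fr).$$
Take $t$ so large that $\eta\le\frac14$, and let $I:=\dot\Fr+3\eta\Fr$. Whenever $\Fr\le\frac12$, the two forms of this bound give
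\begin{equation}\label{e:I}
I\ge\begin{cases}(1-\nu)\sa+\nu\sfb+Q&\text{if }\nu\le2\Fr,\\ \nu^2/4&\text{if }\nu>2\Fr.\end{cases}
\end{equation}
In both cases $I\ge0$. So $\min\{\Fr,\frac12\}\exp(-3\int_t^\infty\eta\frac{ds}s)$ is nondecreasing for large $t$, and $\min\{\Fr,\frac12\}$ has a limit $\lambda\in(0,\frac12]$.

\step{Polynomial growth.}
By \eqref{e:f} and $\sa\ge(\Fr-\nu)^+$,
$$\frac{\dot f}f\ge(1-\eta)\frac{(\Fr-\nu)^++\nu^2}\Fr\ge(1-\eta)\min\{\Fr,\tfrac12\},$$
where the last step follows by minimizing over $\nu\ge0$. Thus $f\ge t^{\lambda-o(1)}$, and \eqref{e:decay} forces $\lambda\le\beta<\frac12$. In particular, $\Fr\to\lambda$ and $H=2f/\Fr\ge t^{\lambda/2}$ for $t$ large.

\step{Pinching.}
Now $I\ge0$ for large $t$ and $\int^\infty I\frac{dt}t<\infty$. By \eqref{e:I}, $\nu\le1+2\sqrt I\le2+I$. Together with $-\eta\le\dot H/H\le\nu+\eta$, this gives the second bound in \eqref{e:doubling}.

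Choose $t_j\to\infty$ with $I(t_j)\to0$. For $j$ large the first case in \eqref{e:I} occurs, and $1-\nu$ is bounded away from zero. So $\sa$, $\nu\sfb$ and $Q$ tend to zero. Since $\nu\ge\Fr-\sa$, also $\sfb\to0$ and $\nu\to\lambda$. This proves \eqref{e:pinch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:power}\,(i)]
Lemma \ref{l:modica} applies, and $A\to0$ by Lemma \ref{l:decay}. If the pair were not two-dimensional, we would have $0<\lim\Fr\le\beta$ for every $\beta\in(0,\frac12)$, which is absurd.
\end{proof}

\section{Proof of the Gibbons conjecture with arbitrary multiplicity}
\begin{proof}[Proof of Theorem \ref{t:log}]
By Lemma \ref{l:modica}, the results of Section \ref{s:freq} apply for every $\beta\in(0,\frac12)$, with $N\ge0$ after a conjugation. As in the previous proof, it suffices to show that $A(t)\to0$. This amounts to ruling out sheets of negative degree. We use that such a sheet would interact with a positive one through the term $\xi_+\xi_-\le\fp$.

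By \eqref{e:bochner}, the nonnegative functions $\xi_\pm$ satisfy $\Delta\xi_\pm\le|u|^2\xi_\pm\le\xi_\pm$. The radial solution of $\Delta v=v$ with $v(0)=1$ is at most $e^{|x|}$, so
\begin{equation}\label{e:harnack}
\xi_-(x)\ge e^{-s}\fint_{B_s(x)}\xi_-\qquad\text{for all }x\in\R^n,\ s>0.
\end{equation}
Fix $\gamma'\in(\gamma,1)$. For $r$ large and $z_0\in B_r^m$, let
$$\ell:=\gamma'\log r,\qquad U:=B^2_\ell\times B_1^m(z_0),\qquad M(z_0):=\int_{\R^2\times B_1^m(z_0)}\xi_+.$$
By \eqref{e:modica} and $\gamma<\gamma'$, we have $\int_{|y|>\ell}w\,dy\to0$ as $r\to\infty$, uniformly for $|z|\le r+1$. Moreover $\xi_\pm\le2w$ and $\int(\xi_--\xi_+)\,dy=4\pi N\ge0$. Hence $\int_U\xi_\pm\ge M(z_0)-o(1)$ for both signs, uniformly in $z_0$. Applying \eqref{e:harnack} at each $x\in U$ with $s=2\ell+2$, we get
$$\big((M(z_0)-o(1))^+\big)^2\le\int_U\xi_+\int_U\xi_-\le C\ell^ne^{2\ell}\int_U\xi_+\xi_-\le C\ell^nr^{2\gamma'}\int_{\R^2\times B_1^m(z_0)}\fp.$$
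The mean of the right-hand side over $z_0\in B_r^m$ is at most $C\ell^nr^{2\gamma'}P(r^2)$. This tends to zero, since $\gamma'<1$ and $P(r^2)\le C_\delta r^{\delta-2}$ for every $\delta>0$ by Lemma \ref{l:decay}. Therefore $r^{-m}\int_{\R^2\times B_r^m}\xi_+\to0$.

As $G_t$ is a superposition of normalized indicators of balls, $\av{\xi_+}\to0$. Finally, \eqref{e:ew} and \eqref{e:moments} give
$$A=\av{e}-\av{\omega_{12}}\le\av{\xi_+}-\int_{\R^n}w\,\Delta G_t\le\av{\xi_+}+Ct^{\beta-1}\to0.\qedhere$$
\end{proof}

\section{The sharp exponent in dimension four}
In this section we prove Theorem \ref{t:power}\,(ii). Extending the pair trivially if $n=3$, we can assume $n=4$. We can also assume $N\ge2$. Indeed, for $|N|=1$ the claim follows from \cite[Theorem 1.9]{DHP}, as \eqref{e:growth} forces the invariant plane to be $\{y=0\}$.

Thus we may take $0<\beta<\frac12$, and $A\to0$ by Lemma \ref{l:decay}. Suppose that the pair is not two-dimensional, and let $\lambda\le\beta$ and $t_j$ be given by Proposition \ref{p:freq}. We will reach a contradiction by showing that $\lambda\ge1/N$.

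\subsection{Rescaling}
We pass to subsequences freely and often omit the index $j$. Let
$$r:=\sqrt{t_j},\qquad h:=\sqrt{H(t_j)},\qquad\kappa:=h/r.$$
By \eqref{e:decay} and \eqref{e:doubling}, both $1/h$ and $\kappa^2r=h^2/r$ tend to zero at least as fast as a power of $1/r$. We use the variables $Y:=y/h$ and $X:=z/r=(s\cos\theta,s\sin\theta)$, with polar frame $e_s,e_\theta$. For a function $F$ on $\R^4$ we write
$$[F](X):=\int_{\R^2}F(y,rX)\,dy.$$
Thus $[e]=2\pi N+[\fe]$. By Proposition \ref{p:freq} and \eqref{e:eta}, we have in $L^1_{loc}(\R^2,dX)$
\begin{gather}
[\fe]=O(\kappa^2),\qquad[|Y|^2e]=O(1),\qquad[(1+|Y|^2)(\fe+|T_{yy}|)]=o(1),\label{e:r1}\\
[\fe-\ft]+[\fp-\ft]=o(\kappa^2),\qquad[q(z+\lambda y,z+\lambda y)]=o(h^2).\label{e:r2}
\end{gather}
For $L>1$ we have $G_t\le Ce^{-L^2/8}G_{2t}$ on $\{s\ge L\}$, and $G_t\le CL^{-2}G_{t/L^2}$ on $\{s\le1/L\}$. By \eqref{e:doubling}, these two regions carry only a small part of $\av{|y|^2e}$ when $L$ is large. Hence, for some fixed $L$,
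\begin{equation}\label{e:nontrivial}
\liminf_{j\to\infty}\int_{\{1/L<s<L\}}[|Y|^2e]\,dX>0.
\end{equation}
Since $dJ=0$ and $|J_{ak}|\le C\sqrt{e\fe}$, test functions $\phi(Y,X)$ satisfy
\begin{equation}\label{e:bv}
|\nabla_X[\phi J_{12}]|\le C\kappa^{-1}[|\nabla_Y\phi|\sqrt{e\fe}]+[|\nabla_X\phi|e].
\end{equation}

\subsection{The blow-down}
\begin{lemma}\label{l:limit}
There is a nonzero $N$-valued map $g=(g_1,\dots,g_N)$ from $\R^2$ to $\R^2$ such that, with
$$\mu_X:=2\pi\sum_i\delta_{g_i(X)},\qquad\mu:=\mu_X\,dX,\qquad|g|^2:=\sum_i|g_i|^2,$$
we have $[\phi e]\to\int\phi\,d\mu_X$ for $\phi\in C_c(\R^4)$ and $[|Y|^2e]\to2\pi|g|^2$, both in $L^1_{loc}$.
\end{lemma}

\begin{proof}
The argument is of Jerrard--Soner type \cite{JS}. Let $\phi(Y)$ range over $1$, $|Y|^2$ and a countable dense subset of $C^1_c(\R^2)$. By \eqref{e:r1} and \eqref{e:bv}, $[\phi J_{12}]$ is bounded in $W^{1,1}_{loc}$. So we can assume that it converges in $L^1_{loc}$ and a.e., and that $[(1+|Y|^2)\fe]\to0$ a.e. Fix a point $X$ where all these limits hold. Then $[(1+|Y|^2)e](X)$ is bounded.

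Since $|dw|\le1$, we have $w\ge\frac1{16}$ within distance $\frac1{16}$ of $Z$. Hence the slice of $Z$ at $z=rX$ lies in the interior of boundedly many disjoint closed disks $U_i$, of bounded radii and with centers $|y_i|\le Ch$. Outside these disks $J=d\fj$, where $\fj:=(1-|u|^{-2})\ang{\nabla u,iu}$ satisfies $|\fj|\le Ce$. Also,
$$\int_{U_i}J=2\pi d_i+\int_{\de U_i}\fj,$$
where the degree $d_i$ is therefore bounded. Integrating by parts outside the disks, we get
$$[\phi J_{12}](X)=2\pi\sum_id_i\,\phi(y_i/h)+O(1/h).$$
Thus the limits are represented by a finite sum of Dirac masses with weights in $2\pi\mathbb Z$ and total mass $2\pi N$. This measure is nonnegative, because $[\fe](X)\to0$. The convergence statements now follow from \eqref{e:r1}, and $g\ne0$ by \eqref{e:nontrivial}.
\end{proof}

We regard a sequence of functions $F$ as a sequence of measures in $(Y,X)$, via $\phi\mapsto\int[\phi F]\,dX$. The measures $-2\kappa^{-1}q_{ak}$ are locally bounded by \eqref{e:r1}, so we can assume that they converge to measures $m_{ak}$. Let $m_s$ and $m_\theta$ be the $\R^2$-valued measures obtained by contracting the index $k$ with $e_s$ and $e_\theta$.

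\begin{lemma}\label{l:homog}
On $\{s>0\}$ we have $m_\theta\ll\mu$ and $m_s=\lambda s^{-1}Y\mu$. The functions
$$E_j(s):=\kappa^{-2}\int_0^{2\pi}[\fe](s,\theta)\,d\theta$$
converge in $L^1_{loc}(0,\infty)$. Moreover, $g(s,\theta)=s^\lambda g(\theta)$, where $g(\theta)$ is a continuous periodic $N$-valued map with selections $g_i\in W^{1,2}(0,2\pi)$, and
\begin{equation}\label{e:rayleigh}
\sum_i\int_0^{2\pi}|g_i'|^2\,d\theta\le\lambda^2\sum_i\int_0^{2\pi}|g_i|^2\,d\theta.
\end{equation}
\end{lemma}

\begin{proof}
For $v,v'\in\R^2\times\{0\}$ we have $q(v,v')=\frac12e\ang{v,v'}-\frac12T(v,v')$, and the last term is negligible by \eqref{e:r1}. By \eqref{e:r2} and Cauchy--Schwarz, we can replace $z=rse_s$ by $-\lambda y$ as an argument of $q$. This gives $m_s=\lambda s^{-1}Y\mu$ and, by Lemma \ref{l:limit},
\begin{equation}\label{e:radial}
\kappa^{-2}[q(e_s,e_s)]\to\pi\lambda^2s^{-2}|g|^2\quad\text{in }L^1_{loc}(\{s>0\}).
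\end{equation}

Next we use that $m=2$. The tensor $[T_{kl}]-2\pi N\delta_{kl}=[\fe]\delta_{kl}-2[q_{kl}]$ is divergence-free on $\R^2$, with trace $2[\fe-\ft]$. Hence, uniformly for bounded $s$,
$$s^2\int_0^{2\pi}[\fe-2q(e_s,e_s)]\,d\theta=2\int_{\{|X|<s\}}[\fe-\ft]\,dX=o(\kappa^2).$$
With \eqref{e:radial}, this proves the convergence of $E_j$. Since $q(e_\theta,e_\theta)\le\fe-q(e_s,e_s)$, it also gives
$$\limsup_{j\to\infty}\kappa^{-2}\int_{\mathcal A}[q(e_\theta,e_\theta)]\,dX\le\pi\lambda^2\int_{\mathcal A}s^{-2}|g|^2\,dX$$
on every annulus $\mathcal A=\{s_1<s<s_2\}$ with $s_1>0$. By Cauchy--Schwarz for $q$ and the Riesz representation theorem, $m_\theta=V\mu$ for a vector field $V$ with
\begin{equation}\label{e:V}
\int_{\R^2\times\mathcal A}|V|^2\,d\mu\le2\pi\lambda^2\int_{\mathcal A}s^{-2}|g|^2\,dX.
\end{equation}

Testing $\div T=0$ with $\phi\,e_k$ and passing to the limit, we get $\de_{X_k}\mu+\sum_a\de_{Y_a}m_{ak}=0$. In polar coordinates,
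$$\de_s\mu_X+\div_Y(\lambda s^{-1}Y\mu_X)=0,\qquad\de_\theta\mu_X+\div_Y(sV\mu_X)=0.$$
The first equation says that $g(s,\theta)=s^\lambda g(\theta)$. By the second one and \cite[Theorem 8.3.1]{AGS}, for a.e.\ $s$ the curve $\theta\mapsto\mu_X$ is absolutely continuous for the quadratic Wasserstein distance, with squared speed at most $s^2\int|V|^2\,d\mu_X$. Thus $g(\theta)$ is an $N$-valued $W^{1,2}$ map, and it has $W^{1,2}$ selections by \cite[Proposition 1.2]{DS}. The squared speed equals $2\pi s^{2\lambda}\sum_i|g_i'|^2$ a.e., so \eqref{e:V} gives \eqref{e:rayleigh}.
\end{proof}

Let $\Sigma\subset\R^2\times S^1$ be the graph of $g(\theta)$. The support of $\mu$ in $\{s>0\}$ is then
$$\hat\Sigma:=\{(s^\lambda Y,s,\theta):(Y,\theta)\in\Sigma,\ s>0\}.$$

\subsection{Absence of necks}
Thin necks between different components of $\hat\Sigma$ would be invisible in $\mu$, but could transmit a force. The next lemma excludes this.

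\begin{lemma}\label{l:neck}
If $\mathcal K\subset\{s>0\}\setminus\hat\Sigma$ is compact, then $\int[\mathbf 1_{\mathcal K}|T_{yy}|]\,dX=o(\kappa^2)$.
\end{lemma}

\begin{proof}
Fix a compact neighborhood $\mathcal K'$ of $\mathcal K$ and a cut-off $0\le\phi\le1$, equal to $1$ near $\mathcal K'$ and compactly supported in $\{s>0\}\setminus\hat\Sigma$. Then $\Phi:=[\phi J_{12}]\to0$ in $L^1$.

Cover the range of $s$ on $\mathcal K$ by consecutive intervals $I$ of length $\ell:=(\log r)^2/r$, and denote by $3I$ and $5I$ their concentric dilations. Call $I$ \emph{active} if the rescaled set $Z$ meets $\mathcal K'\cap\{s\in3I\}$. If $I$ is not active, then in the original variables $\mathcal K\cap\{s\in I\}$ has distance at least $(\log r)^2$ from $Z$. By \eqref{e:modica}, the inactive intervals contribute less than any power of $1/r$.

\step{The total length of the active intervals tends to zero.}
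Fix $\Lambda>1$. The intervals with $\fint_{5I}E_j>\Lambda$ have total length at most $C/\Lambda$. Let $I$ be an active interval with $\fint_{5I}E_j\le\Lambda$, and let $(y_0,z_0)\in Z$ be a point witnessing that it is active, at angle $\theta_0$. For the moment we view $\Phi$ and $[\fe]$ as functions of $z$. We have
$$\int_{\{s\in5I\}}[\fe]\,dz\le C\Lambda\kappa^2r(\log r)^2\to0.$$
Since $w\ge\frac1{16}$ on $B_{1/16}(y_0,z_0)$ and $\Phi\ge[\phi e]-[\fe]$, the mean of $\Phi$ on $B_{1/32}(z_0)$ is at least an absolute constant $c>0$.

By \eqref{e:bv}, $|\nabla_z\Phi|\le Ch^{-1}(1+[\fe])$. The region $S:=\{s\in5I,\ |\theta-\theta_0|\le\ell\}$ is uniformly bi-Lipschitz to a square of side $(\log r)^2$ in the variable $z$. By Poincar\'e's inequality, $\Phi$ is within $Ch^{-1}(\log r)^6\to0$ of a constant in $L^1(S,dz)$. This constant must be at least $c-o(1)$. So $\bar\Phi(\theta):=\fint_{5I}\Phi(s,\theta)\,ds$ is at least $c/2$ at some angle.

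By \eqref{e:bv} and Cauchy--Schwarz, the oscillation of $\bar\Phi$ on an arc of length $\delta$ is at most
$$C\Lambda^{1/2}(\delta+\Lambda\kappa^2)^{1/2}+C(\delta+\Lambda\kappa^2).$$
Hence $\bar\Phi\ge c/4$ on an arc whose length $\delta(\Lambda)>0$ does not depend on $j$ or $I$. Since $\Phi\to0$ in $L^1$ and the intervals $5I$ have bounded overlap, the total length of these intervals tends to zero. The claim follows by letting $\Lambda\to\infty$.

\step{The active intervals carry no stress.}
Let $\mathcal B$ be the union of the active intervals $I$, and $\mathcal B'$ the union of the corresponding $3I$. By Lemma \ref{l:homog} the functions $E_j$ are locally equi-integrable, so
$$\int_{\{s\in\mathcal B'\}}[\fe]\,dX=o(\kappa^2).$$
By \eqref{e:r2} and $\fp\le\fe+(\fp-\ft)$, the same holds for $[\fp]$. Since $|D|$ is bounded, \eqref{e:D} gives $|D|\le\mathcal G*\fe$, where $\mathcal G$ is the fundamental solution of $-\Delta+\frac12$. This kernel has mass $2$ and decays exponentially, so
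$$\int_{\{s\in\mathcal B\}}[|D|]\,dX\le2\int_{\{s\in\mathcal B'\}}[\fe]\,dX+O(r^{-3})=o(\kappa^2).$$
We conclude by the first bound in Lemma \ref{l:D}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{t:power}\,(ii)]
The graphs of $g_1,\dots,g_N$ join up into closed curves in $\R^2\times S^1$, and two such curves which meet can be spliced into one. So each connected component $\Sigma_0$ of $\Sigma$ is traced, with the correct multiplicity, by a single $W^{1,2}$ curve $g^0:\R/2\pi N_0\mathbb Z\to\R^2$ with $N_0\le N$.

We claim that $g^0$ has zero mean. Take $\chi_0\in C^\infty_c(\R^2\times S^1)$ equal to $1$ near $\Sigma_0$ and to $0$ near $\Sigma\setminus\Sigma_0$. Take also a nonzero $\zeta\in C_c^\infty(0,\infty)$ with $\zeta\ge0$, and let $\chi:=\zeta(s)\chi_0(s^{-\lambda}Y,\theta)$. Testing $\div T=0$ with $\chi e_a$ gives
$$\int\Big[\kappa^{-2}\sum_bT_{ab}\,\de_{Y_b}\chi-2\kappa^{-1}\sum_kq_{ak}\,\de_{X_k}\chi\Big]\,dX=0.$$
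The first term tends to zero by Lemma \ref{l:neck}, as $\nabla_Y\chi$ vanishes near $\hat\Sigma$. By Lemma \ref{l:homog}, the limit of the second one is the $a$-th component of
$$2\pi\lambda\int_0^\infty\zeta'(s)s^\lambda\,ds\int_0^{2\pi N_0}g^0\,d\theta.$$
The first integral is nonzero because $\lambda>0$, and the claim follows.

Wirtinger's inequality now gives $\int|(g^0)'|^2\ge N^{-2}\int|g^0|^2$. Summing over the components and comparing with \eqref{e:rayleigh}, we get $\lambda\ge1/N$, since $g\neq0$. This contradicts $\lambda\le\beta<1/N$.
\end{proof}

\section{The density threshold}
We use the following facts from \cite{PS}, in the form given in \cite[Theorem 4.1, Remark 4.2 and the proof of Proposition 5.3]{DHP}. Consider critical points of $E_\epsilon$ with $\epsilon\to0$ and locally bounded energy, either on a closed manifold or obtained by translating and rescaling an entire solution with $\Theta<\infty$. Along a subsequence:
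\begin{itemize}
\item the measures $\frac1{2\pi}e_\epsilon$ converge to the weight $\mu_V$ of a stationary integral $(n-2)$-varifold $V$, whose support contains all limits of zeros;
\item the currents dual to $\frac1{2\pi}J$ converge to an integral cycle $\Gamma$ with $|\Gamma|\le\mu_V$;
\item where $V$ is a plane of multiplicity one, $\Gamma$ is this plane with one of its two orientations.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t:threshold}]
The two statements are proved separately.

\step{Rigidity for $n\le4$.}
A blow-down $V$ is a nonzero stationary integral cone with density $\Theta/2\pi<2$. By a diagonal argument, its tangent cones are also limits of rescalings of the pair. No such limit consists of three distinct half-planes (half-lines if $n=3$) of multiplicity one with a common edge. Otherwise $\de\Gamma$ would be an odd multiple of the edge.

A nonzero one-dimensional stationary integral cone with density less than $2$ is either a line or three distinct half-lines, with multiplicity one. So $V$ is a line if $n=3$. If $n=4$, tangent cones at points $x\ne0$ split off a line, and hence are planes of multiplicity one. By Allard's theorem \cite{Allard}, the link of $V$ is a union of great circles. Its length is less than $4\pi$, so there is only one. In both cases $\Theta=2\pi$, and \cite[Theorem 1.9]{DHP} applies.

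\step{A counterexample for $n\ge5$.}
By taking products, it suffices to treat $n=5$. We minimize in a symmetry class, as one does for saddle solutions \cite{CT}. Write points of $S^5$ as $(p,p',s,s')\in\R^2\times\R^2\times\R\times\R$, and let
$$\Sigma:=\{|p|=|p'|,\ s=0\}.$$
At the pole $s'=1$ this set is tangent to the cone over the Clifford torus, which has density $2\pi^2/4\pi=\pi/2$. Let $\sigma_1$ exchange $p$ and $p'$, and let $\sigma_2$ change the sign of $s$. Consider the pairs on the trivial bundle which are invariant under $O(2)\times O(2)$ and satisfy
$$\sigma_1^*(u,\alpha)=(-\bar u,-\alpha),\qquad\sigma_2^*(u,\alpha)=(\bar u,-\alpha).$$
This class is preserved by truncating $|u|$ at $1$ and by passing to the Coulomb gauge. So the direct method gives a minimizer $(u_\epsilon,\alpha_\epsilon)$ of $E_\epsilon$ in it. Averaging variations over the symmetry group shows that it is a critical point, and it is smooth by elliptic regularity in the Coulomb gauge. On $\Sigma$ the value of $u_\epsilon$ is both real and imaginary, hence zero.

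The map $F:=((|p|-|p'|)/\sqrt2,s)$ is $1$-Lipschitz, and it is a Riemannian submersion along $\Sigma$ away from the poles. The push-forward of the volume by $F$ has a density which is continuous near $0$, with value $\hau^3(\Sigma)$ there. The pullback by $F/\epsilon$ of the radial vortex of degree one lies in our class. Therefore
$$\limsup_{\epsilon\to0}E_\epsilon(u_\epsilon,\alpha_\epsilon)\le2\pi\hau^3(\Sigma).$$
A limit varifold has density at least $1$ on $\Sigma$, so it is exactly $\Sigma$ with multiplicity one.

By \cite[Theorem 4.3]{PS}, the function $r\mapsto e^{Cr}r^{-3}\int_{B_r}e_\epsilon+Cr$ is nondecreasing for small $r$, with $C$ independent of $\epsilon$. Apply this at the pole and rescale by $1/\epsilon$. By the interior estimates in the Coulomb gauge \cite[Appendix]{PS}, we obtain in the limit an entire critical point on $\R^5$ with $\Theta\le2\pi\cdot\frac\pi2=\pi^2$. It vanishes on the cone over the Clifford torus. So $\Theta>0$, and its zero set is not a finite union of parallel planes.
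\end{proof}

\section{Sharpness of the assumptions}
Both examples below extend to higher dimensions by taking products.

\begin{proposition}\label{p:poly}
For every $N\ge2$ there is an entire critical point on $\R^4$ of degree $N$ which is not two-dimensional, has $\Theta=2\pi N$, and satisfies \eqref{e:growth} with $\beta=1/N$.
\end{proposition}

\begin{proof}
We view $y$ and $z$ as complex numbers and let $f:=y^N-z$. By \cite[Theorem 2 and its proof]{Badran}, there is a critical point with $\Theta<\infty$ of the form $u=e^{-\phi/2}f$, where
$$\Delta\phi=2w,\qquad|f|^2\le e^\phi\le|f|^2+C(1+|y|)^{2N-2}.$$
Its zero set is $\{y^N=z\}$. On $Z$ we get $|y^N-z|\le C(1+|y|)^{N-1}$, which gives \eqref{e:growth}.

As $R\to\infty$, we have $\phi(Rx)-2N\log R\to2N\log|y|$ in $L^1_{loc}$. Hence $R^2w(Rx)$ converges to $2\pi N$ times the area measure of $\{y=0\}$, and \eqref{e:ew} gives $\Theta\le2\pi N$. The opposite inequality holds because each slice has energy at least $2\pi N$, concentrated where $|y|\le C(1+|z|)^{1/N}$ up to exponentially decaying tails.
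\end{proof}

\begin{proposition}\label{p:wild}
There is an entire critical point on $\R^3$ which is not two-dimensional, although $|u|\to1$ as $|y|\to\infty$, uniformly in $z$.
\end{proposition}

\begin{proof}
Let $U:=\{z>1,\ |y|<e^{-z^2}\}$. We first use Runge's pole-pushing argument. Choose balls $B_k\subset U$ with centers $p_k\to\infty$ and $p_k\in\frac12B_{k+1}$. Let $f_0:=|x-p_0|^{-1}$, and let $f_{k+1}$ be a partial sum of the exterior harmonic expansion of $f_k$ about $p_{k+1}$, chosen so that
$$\|f_{k+1}-f_k\|_{L^\infty(\R^3\setminus B_{k+1})}+\|df_{k+1}-df_k\|_{W^{1,2}(\R^3\setminus B_{k+1})}\le2^{-k}\delta.$$
The limit $f$ is harmonic on $\R^3$. The form $\alpha_0:=\de_2f\,dy_1-\de_1f\,dy_2$ satisfies $d^*d\alpha_0=0$ and lies in $W^{1,2}(\R^3\setminus U)$. For $\delta$ small $d\alpha_0$ is nonzero, so, being harmonic, it is not in $L^2(\R^3)$.

A logarithmic cut-off between $|y|=e^{-z^2}$ and $|y|=e^{-z^2/2}$ has energy $O(z^{-2})$ on each slice. So there is $0\le\chi\le1$ vanishing on $U$ with $1-\chi\in W^{1,2}(\R^3)$. Hence the functional
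$$\int_{\R^3}|du-i(\alpha_0+\alpha_1)u|^2+|d\alpha_1|^2+\tfrac14(1-|u|^2)^2$$
is finite at $(u,\alpha_1)=(\chi,0)$. The direct method, with $|u|\le1$ and $\alpha_1\in\dot W^{1,2}$ co-closed, gives a minimizer. By gauge invariance and $d^*d\alpha_0=0$, the pair $(u,\alpha_0+\alpha_1)$ is a critical point of $E_1$, and it is smooth by elliptic regularity. It is not the vacuum, since $d\alpha_0\notin L^2$.

Its energy on unit balls disjoint from $U$ tends to zero as the centers diverge. By interior estimates, $|u|\to1$ uniformly as $|y|\to\infty$. Finally, every line moves away from $U$ in at least one direction, so the energy density is not invariant along any direction.
\end{proof}

\end{document}
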